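\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator*{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ind}{\mathbb{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}[theorem]{Algorithm}

\title{Almost Satisfying Unique Games on Certified Small-Set Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

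\begin{abstract}
We give a polynomial-time constant-factor approximation for the fraction of violated constraints in a unique games (UG) instance whose constraint graph has a low-degree sum-of-squares (SoS) certificate of small-set expansion. If sets of measure below $\delta$ are certified to have expansion about $\lambda$, and the instance has value $1-\eps$, we find an assignment of value
\[
1-O\Big(\eps/\lambda+\eps\sqrt{\log(2/\delta)/\lambda}\Big).
\]
The constraints may be arbitrary permutations of an alphabet of any size. The previous algorithm, due to Bafna, Barak, Kothari, Schramm and Steurer, needs affine constraints, a hypercontractivity certificate and $\eps\le\lambda^2/100$, and the value it guarantees is a small constant. Under the Unique Games Conjecture our ratio is optimal up to a constant factor whenever $\delta\ge e^{-1/\lambda}$. We also obtain constant value for every $\eps<\lambda/3$, which is hard for $\eps>\lambda$.

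On the $\alpha$-noisy hypercube and short code graphs we obtain value $1-O(\eps/\sqrt\alpha)$. By a separate argument we give an additive approximation scheme for all 2-CSPs over a fixed alphabet on the Johnson graph.
\end{abstract}

\tableofcontents

\section{Introduction}

In a \emph{unique game}, each edge of a graph requires the label of one endpoint to be a given permutation of the label of the other. Khot's \emph{Unique Games Conjecture} (UGC)~\cite{Khot} asserts that it is NP-hard to tell almost satisfiable instances from almost unsatisfiable ones, and a proof has recently been announced~\cite{OAI}. Efficient algorithms must therefore use some structure in the instance, and the best understood kind is expansion of the constraint graph. On expanders, and more generally on graphs with few large eigenvalues, an almost satisfiable instance can be almost satisfied in polynomial time~\cite{AKKSTV,MM,BRS,GS}.

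The noisy hypercube and the short code graph~\cite{BGHMRS}, which underlie the classical integrality gaps, have unboundedly many large eigenvalues. However, their small sets expand, and low-degree SoS proves this through a hypercontractive inequality~\cite{BBHKSZ}. Bafna, Barak, Kothari, Schramm and Steurer~\cite{BBKSS} turned such certificates into an algorithm. Call a graph \emph{$(\lambda,C,D)$-certifiably hypercontractive} if the inequality $\|\Pi_\lambda f\|_4^4\le C\|f\|_2^4$ has a degree-$D$ SoS proof, where $\Pi_\lambda$ projects onto the Laplacian eigenvalues that are at most $\lambda$. Their main theorem takes an \emph{affine} instance of value $1-\eps$ on such a graph, with $\eps\le\lambda^2/100$, and finds an assignment of value $\eps\lambda^4/(64C)$.

This is much weaker than what is known for expanders. The guarantee does not approach $1$, the admissible $\eps$ is quadratic in $\lambda$, and the proof depends on the group structure of the constraints. The extension to general permutations was left open again in the follow-up work of Bafna and Minzer~\cite{BM}.

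In this work we remove these three restrictions, and we allow any SoS proof of small-set expansion as the certificate. The main step is to show that, on a certified small-set expander, a conditioned SoS solution has small entropy at a typical vertex. This entropy then takes the place of the logarithm of the alphabet size in Gaussian rounding.

\subsection{Our Results}

Write $L$ for the normalized Laplacian and $\E f$ for the mean of $f$ under the stationary measure. If $f$ is the indicator of a set, then $\ip{f,Lf}$ is the weight of its boundary.

\begin{definition}\label{def:cert}
Let $\lambda,\delta\in(0,1]$ and let $D\ge4$ be even. A graph is a \emph{$(\lambda,\delta,D)$-certified small-set expander} if every degree-$D$ pseudoexpectation over $f\in\{0,1\}^V$ satisfies
\begin{equation}\label{eq:cert}
\pE\,\ip{f,Lf}\ \ge\ \lambda\,\pE\big[\E f-(\E f)^2/\delta\big].
\end{equation}
\end{definition}

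In such a graph, sets of measure at most $\delta/2$ have expansion at least $\lambda/2$. Conversely, \emph{any} constant-degree SoS proof that small sets expand can be brought into this form (Lemma~\ref{lem:any}). A graph with spectral gap $\lambda$ satisfies the definition with $\delta=1$.

\begin{theorem}[Unique games on certified small-set expanders]\label{thm:main}
Let $I$ be a unique games instance, with arbitrary permutation constraints over $k$ labels, on an $n$-vertex $(\lambda,\delta,D)$-certified small-set expander. Suppose that $\val(I)\ge1-\eps$. A randomized algorithm finds an assignment whose expected value is at least
\begin{enumerate}
\item $1-O\big(\eps/\lambda+\eps\sqrt{\log(2/\delta)/\lambda}\big)$, for every $\eps\ge0$;
\item $\Omega\big(\delta^{O(\eps^2/\lambda)}\big)$, if $\eps\le10^{-5}\lambda$;
\item $\delta\Delta^2/(8\lambda)$, if $\Delta:=\frac{(1-\eps)^2}{1+\eps}-(1-\lambda)$ is positive. This holds in particular when $\eps<\lambda/3$.
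\end{enumerate}
The implied constants are absolute. The expected running time is $(nk)^{O(D+T)}$, where $T=O(\delta^{-2}\log(2/\delta))$ in parts 1 and 2, and $T=O(\lambda/(\delta\Delta))$ in part 3.
\end{theorem}

Part 1 holds even when $\eps$ tends to zero with $n$, so it is a constant-factor approximation for the minimization version of the problem. Part 3 covers instances of arbitrarily small value, provided that $\lambda$ is close enough to $1$. In the setting of~\cite{BBKSS} we get the following.

\begin{corollary}[Certifiably hypercontractive graphs]\label{cor:hyp}
Fix $\lambda\in(0,1)$, $C$ and $D$. Given any unique games instance of value at least $1-\eps$ on a $(\lambda,C,D)$-certifiably hypercontractive graph, one can find in polynomial time an assignment of expected value at least $1-O\big(\eps/\lambda+\eps\sqrt{\log(2C)/\lambda}\big)$. If $\eps\le\lambda/12$, the expected value is also at least $\lambda/(128C)$.
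\end{corollary}

\begin{corollary}[Noisy hypercube and short code]\label{cor:cube}
Fix $\alpha\in(0,1/4)$ and $c\in(0,1/2]$. For unique games on the $\alpha$-noisy hypercube or the $\alpha$-noisy short code graph, of sufficiently large order, one can find in polynomial time an assignment of expected value at least
\begin{enumerate}
\item $\max\big\{1-O(\eps/\sqrt\alpha),\ \Omega(e^{-O(\eps^2/\alpha)})\big\}$, if the instance has value at least $1-\eps\ge1/2$;
\item $c^{O(1/\alpha)}$, if the instance has value at least $c$.
\end{enumerate}
\end{corollary}

The bound in~\cite{BBKSS} for these graphs is $\mathrm{poly}(\eps)\,e^{-O(\sqrt\eps/\alpha)}$, for affine instances and small $\eps$. A standard padding argument shows that the dependence on $\lambda$ in Theorem~\ref{thm:main} is the right one.

\begin{proposition}[Hardness]\label{prop:hard}
Assume the UGC, and fix rational $\eps,\lambda\in(0,1)$. On affine instances whose constraint graph has spectral gap at least $\lambda$, it is NP-hard to distinguish value at least $1-\eps$ from
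\begin{enumerate}
\item value at most $1-\eps/(5\lambda)$, if $\eps\le\lambda<1/5$;
\item value at most $\eta$, for any constant $\eta\in(0,1-\eps)$, if $\eps>\lambda$.
\end{enumerate}
\end{proposition}

\begin{remark}[What remains open]\label{rem:open}
The best possible statement would be value $1-O(\eps/\lambda)$, with $\delta$ affecting only the running time. Theorem~\ref{thm:main} proves this when $\delta\ge e^{-O(1/\lambda)}$. For smaller $\delta$ we can neither remove the term $\eps\sqrt{\log(2/\delta)/\lambda}$ nor show that it is needed. We also do not locate the threshold for constant value more precisely than between $\eps=\lambda/3$ and $\eps=\lambda$.
\end{remark}

Finally, we consider the $(n,\ell,\alpha)$-Johnson graph, which is not a small-set expander. Its vertices are the $\ell$-subsets of $[n]$, and two of them are adjacent if they share exactly $(1-\alpha)\ell$ elements. Here the constraints need not even be unique.

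\begin{theorem}[2-CSPs on the Johnson graph]\label{thm:johnson}
Let $\ell,k\ge2$, $\alpha\ell\in\{1,\dots,\ell\}$ and $\eta\in(0,1/2]$. Suppose that every edge of the $(n,\ell,\alpha)$-Johnson graph carries an arbitrary constraint over $k$ labels. A randomized algorithm finds an assignment whose expected value is within $\eta$ of the optimum, in time $(nk)^{N}$ with $N=(\ln(2k)/\eta)^{\ell^{O(\ell)}}$.
\end{theorem}

\subsection{Comparison with prior work}

\paragraph{Certified small-set expanders.}
The idea of applying an expansion certificate to the set on which independent samples of a pseudodistribution agree is due to~\cite{BBKSS}. That paper uses two samples and partitions the vertices by the difference of their labels, which requires affine constraints. Intersections of more than two samples were used for independent sets by Bafna, Hsieh and Kothari~\cite{BHK}. We weight the agreement set by the label probabilities, and we let the number of samples depend on those probabilities.

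\paragraph{Other restricted constraint graphs.}
Makarychev and Makarychev~\cite{MM} obtain value $1-O(\eps/h)$ on graphs of edge expansion $h$, when $\eps$ is small compared with the spectral gap. The algorithms of~\cite{ABS,BRS,GS} take time exponential in the number of large eigenvalues, which is superpolynomial for the graphs of Corollary~\ref{cor:cube}. Small-set expanders can be handled without a certificate when $\eps$ is small in terms of $\delta$~\cite{AIMS}. Also without a certificate, Braverman and Minzer~\cite{BrM} approximate the number of uncut edges in Max-Cut within a factor polynomial in $1/\delta$ and $1/\lambda$.

\paragraph{Rounding techniques.}
We reduce global correlation by conditioning, as in~\cite{BRS,RT}. Our Gaussian rounding follows Charikar, Makarychev and Makarychev~\cite{CMM}, whose guarantees are $1-O(\sqrt{\eps\log k})$ and roughly $k^{-\eps/2}$. We present it through repeated trials, as in~\cite{KT} and in the work on orthogonal separators~\cite{ChMM,KMM,LM}. Our version of the analysis has entropy in place of $\log k$.

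\paragraph{Johnson graphs.}
For affine instances, \cite{BBKSS} obtain a value that decays with $\ell$. Bafna and Minzer~\cite{BM} obtain value $2^{-O(\sqrt\eps/\alpha)}$ in time $n^{\mathrm{poly}(\ell,k,1/\eps)}$. They also treat small completeness, as well as Grassmann graphs and high-dimensional expanders, which we do not consider. For fixed $\ell$ and $k$, Theorem~\ref{thm:johnson} improves both Johnson graph results to an approximation scheme for general constraints. Our exponent is much larger as a function of $\ell$, and unlike that of~\cite{BBKSS} it grows with $k$. The rounding is a finite version of the Aldous--Hoover representation of exchangeable arrays~\cite{Aldous,Hoover}. Karpinski and Mark\'o~\cite{KM} proved, non-effectively, that related optimization parameters of dense hypergraphs can be estimated by sampling.

\section*{Organization}

Section~\ref{sec:overview} outlines the proofs. Section~\ref{sec:round} rounds pseudodistributions of low entropy. Section~\ref{sec:sse} bounds the entropy on certified small-set expanders and proves Theorem~\ref{thm:main}. Section~\ref{sec:cube} derives the corollaries, Section~\ref{sec:johnson} treats the Johnson graph, and Section~\ref{sec:hard} proves Proposition~\ref{prop:hard}. Appendix~\ref{app:sos} contains SoS background, and Appendix~\ref{app:cert} converts other certificates into the form~\eqref{eq:cert}.

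\section*{Preliminaries and Notation}

A \emph{unique games instance} over an alphabet $\Sigma$ is a distribution over constraints $e=(v,w,\sigma)$, where $v,w\in V$ and $\sigma$ is a permutation of $\Sigma$. We take it to be invariant under $(v,w,\sigma)\mapsto(w,v,\sigma^{-1})$. An assignment $x$ satisfies $e$ if $x_w=\sigma(x_v)$. Its value is the probability that it satisfies a random constraint, and $\val(I)$ is the largest value. The instance is \emph{affine} if every $\sigma$ is a translation of an abelian group.

The law of $(v,w)$ is the \emph{constraint graph}, and the law of $v$ is its stationary measure $\pi$. Norms and inner products are taken with respect to $\pi$, and $\E_u$, $\E_v$, $\E_{u,v}$ denote averages over independent samples from $\pi$. We write $\ip{f,Af}=\E_e f_vf_w$ and $L=\mathrm{Id}-A$. As usual, we ignore numerical precision in solving semidefinite programs and sampling Gaussians.

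\paragraph{Pseudodistributions.}
The SoS relaxation has variables $X_{v,b}$ for $v\in V$ and $b\in\Sigma$, and axioms $X_{v,a}X_{v,b}=\Ind[a=b]X_{v,b}$ and $\sum_bX_{v,b}=1$. A \emph{degree-$D$ pseudodistribution} $\mu$ is given by a linear functional $\pE$ on polynomials of degree at most $D$. It satisfies $\pE1=1$, is nonnegative on squares, and vanishes on multiples of the axioms. We always have $D\ge4$, so $\mu$ gives a true distribution on the labels of any two vertices. Put
\[
p_v(b)=\pE X_{v,b},\qquad p_{uv}(a,b)=\pE X_{u,a}X_{v,b},\qquad q_{uv}(a,b)=\frac{p_{uv}(a,b)}{p_u(a)},\qquad s_v(b)=\ln\frac1{p_v(b)}.
\]
Sums involving $q_{uv}$ omit the labels with $p_u(a)=0$. We call $s_v(b)$ the \emph{surprisal} of the label. For $J\subseteq[0,\infty)$ and $K\ge1$, define
\[
W(J)=\E_v\sum_{b:\,s_v(b)\in J}p_v(b),\qquad
H_K=\E_v\sum_{b:\,1/4\le s_v(b)\le K}p_v(b)s_v(b).
\]
Thus $H_K$ is the average entropy of a vertex, leaving out the very likely and the very unlikely labels. The \emph{global correlation} of $\mu$ is
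\[
\Gamma=\E_{u,v}\sum_{a,b}p_u(a)\big(q_{uv}(a,b)-p_v(b)\big)^2.
\]

\paragraph{Notation along a constraint.}
For a constraint $e=(v,w,\sigma)$ and a label $b$ we abbreviate
\[
p=p_v(b),\quad p'=p_w(\sigma b),\quad y=p_{vw}(b,\sigma b),\quad d=p+p'-2y,\quad M=\max(p,p'),
\]
and we write $s,s'$ for the two surprisals. Let $\cS[F]=\E_e\sum_bF(e,b)$, and let $\eps_\mu=1-\cS[y]$ be the pseudoprobability of violating a constraint. An expression with a factor $y$ is read as $0$ when $y=0$. We have $0\le y\le\min(p,p')$, and
\begin{equation}\label{eq:basic}
\cS[p]=\cS[p']=1,\qquad \cS[d]=2\eps_\mu,\qquad |p-p'|\le M-y\le d,\qquad y|s-s'|\le d.
\end{equation}
The last inequality follows from $\ln x\le x-1$ with $x=M/\min(p,p')$.

\section{Overview of our techniques}\label{sec:overview}

\subsection{From expansion to entropy}

Suppose that $\mu$ is a true distribution over assignments of value $1-\eps$. Suppose also that the labels of two random vertices are nearly independent, which conditioning can arrange, and that each label in use has probability $e^{-h}$ with $h\ge1$. Draw $m+1$ independent assignments, and let $F$ be the set of vertices at which they all agree. This set has expected measure $e^{-hm}$. The constraints are permutations, so a constraint satisfied by all the samples cannot leave $F$. Hence $F$ has expansion $O(m\eps)$ on average.

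For $m\approx\log(1/\delta)/h$ the set $F$ is small, so its expansion must be about $\lambda$ or more. If $\eps\ll\lambda$, this forces
\[
h=O\big(\eps\log(1/\delta)/\lambda\big).
\]
The indicator of $F$ is linear in each sample. The certificate therefore applies to pseudodistributions with no loss in degree, however large $m$ is.

In general the labels have different probabilities. A label of probability $p$ is chosen by all the samples with probability $p^{m+1}$, so we give it weight $p^{-m}$. We write this weight as an integral of thresholds, which keeps the sets Boolean. We then run the argument on the labels with surprisal in $[h,2h]$, and integrate over $h$.

\subsection{From entropy to an assignment}

We first fix every vertex that has a dominant label, at a cost of $O(\eps)$. On the other vertices, Gaussian rounding costs about $\sqrt{\eps h}=O(\eps\sqrt{\log(1/\delta)/\lambda})$. The labels that are too unlikely for this analysis have total mass $O(\eps/\lambda)$. These are the two terms in Theorem~\ref{thm:main}.

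The entropy bound itself cannot be improved. Take equality constraints over $\{0,1\}^t$ on the $\alpha$-noisy hypercube, and label each vertex by its bits in $t$ random coordinates. This violates at most $\eps=\alpha t$ of the constraints. In high dimension, the entropy of a typical vertex stays of order $\eps/\alpha$ after conditioning on a bounded number of random vertices.

\subsection{Johnson Graphs}

Here one round of conditioning does not make the labels independent, because sets with common elements stay correlated. We sample in $\ell+1$ stages. Stage $j$ attaches to each $j$-set $B$ the labels of certain $\ell$-sets, obtained by completing $B$ with random seed elements. We choose the numbers of seeds so that a few more seeds would reveal almost nothing new. The other elements of a random edge can be viewed as such extra seeds, and so independent sampling within each stage is nearly correct on that edge.

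\section{Rounding pseudodistributions of low entropy}\label{sec:round}

The results of this section hold on every constraint graph. Let $\bar\Phi(t)$ be the probability that a standard Gaussian is at least $t$.

\begin{algorithm}[Gaussian rounding at rate $\kappa\in(0,1/2\rbrack$]\label{alg:gauss}
Repeat the following trial independently until every vertex is assigned.
\begin{enumerate}
\item Sample centered Gaussians $g_{v,b}$, one for each label with $p_v(b)>0$, with covariance $p_{uv}(a,b)/\sqrt{p_u(a)p_v(b)}$. This matrix is positive semidefinite.
\item \emph{Select} the label $b$ at $v$ if $\bar\Phi(g_{v,b})\le\kappa p_v(b)$.
\item Put $Z_v=b$ if $b$ is the only label selected at $v$, and $Z_v=\bot$ if there is no such label. If $v$ is unassigned and $Z_v\ne\bot$, assign it the label $Z_v$.
\end{enumerate}
\end{algorithm}

\begin{algorithm}[Threshold \& Round]\label{alg:thr}
Choose $\tau\in[1/2,3/4]$ uniformly. If $p_v(b)>\tau$, \emph{fix} the vertex $v$ to the label $b$. Label the remaining vertices by an independent run of Algorithm~\ref{alg:gauss} with $\kappa=1/2$.
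\end{algorithm}

\begin{theorem}\label{thm:round}
Let $\mu$ be a pseudodistribution of degree at least $4$.
\begin{enumerate}
\item For every $K\ge1$, the expected fraction of constraints violated by Algorithm~\ref{alg:thr} is
\[
O\big(\eps_\mu+W((K,\infty))+\sqrt{\eps_\mu H_K}\big).
\]
\item Suppose that $\eps_\mu\le1/100$, $h\ge1$ and $W((h,\infty))\le1/4$. Then Algorithm~\ref{alg:gauss} with $\kappa=e^{-h}/100$ has expected value at least $e^{-40\eps_\mu h}/100$.
\end{enumerate}
\end{theorem}

We use two standard Gaussian estimates.

\begin{fact}\label{fact:gauss}
Let $g,g'$ be jointly Gaussian standard variables with correlation $\rho\in[0,1]$. Let $t\ge0$ and $x=\bar\Phi(t)$. Then $\Pr[g\ge t>g']=O\big(x\sqrt{(1-\rho)\ln(1/x)}\big)$. If $\rho>0$, then $\Pr[g\ge t,\,g'\ge t]\ge\frac\rho2x^{1/\rho^2}$.
\end{fact}

\begin{proof}
Recall that $\Omega(e^{-t^2/2}/(1+t))\le x\le e^{-t^2/2}$. The derivative of $\Pr[g\ge t,g'\ge t]$ in $\rho$ is the joint density at $(t,t)$, which is $O(e^{-t^2/2}/\sqrt{1-\rho})$. Integrating from $\rho$ to $1$ gives the first bound.

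For the second, write $g'=\rho g+\sqrt{1-\rho^2}\,g''$ with $g''$ independent of $g$. It suffices that $g\ge t/\rho$ and $g''\ge0$. Since $te^{t^2/2}\bar\Phi(t)$ is increasing, $\bar\Phi(t/\rho)\ge\rho\, x\,e^{-(\rho^{-2}-1)t^2/2}\ge\rho\,x^{1/\rho^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
In one trial, the labels at a given vertex are selected independently, with probabilities $\kappa p_v(b)$. So $\kappa/2\le\Pr[Z_v\ne\bot]\le\kappa$, and the expected number of trials is $O(\kappa^{-1}\log(2n))$. Fix $e=(v,w,\sigma)$ and put $\sigma(\bot)=\bot$. Consider the first trial in which $Z_v$ or $Z_w$ differs from $\bot$. If $Z_w=\sigma(Z_v)$ in that trial, then $e$ is satisfied. Hence, for Algorithm~\ref{alg:gauss},
\begin{equation}\label{eq:trial}
\Pr[e\text{ violated}]\le\frac2\kappa\Pr[Z_w\ne\sigma(Z_v)],\qquad
\Pr[e\text{ satisfied}]\ge\frac1{2\kappa}\Pr[Z_w=\sigma(Z_v)\ne\bot].
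\end{equation}
When $p,p'>0$, the correlation $\rho$ of $g_{v,b}$ and $g_{w,\sigma b}$ satisfies
\begin{equation}\label{eq:rho}
\rho=y/\sqrt{pp'}\ge y/M\ge1-d/p.
\end{equation}

\emph{Part 1.} Call $e$ \emph{split} if, for some $b$, exactly one of $p,p'$ exceeds $\tau$. By~\eqref{eq:basic},
\begin{equation}\label{eq:split}
\Pr_{\tau,e}[e\text{ is split}]\le4\,\cS[|p-p'|]\le8\eps_\mu.
\end{equation}
If $e$ is not split, then either both endpoints are fixed and $e$ is satisfied, or neither is fixed. In the second case every label at $v$ has $p\le3/4$, and so $s\ge1/4$.

Consider a constraint of the second kind. If $Z_w\ne\sigma(Z_v)$, then for some $b$ exactly one of $(v,b)$ and $(w,\sigma b)$ is selected. For a given $b$ with $pp'=0$, this has probability $|p-p'|/2\le d$. Otherwise choose $t$ with $\bar\Phi(t)=p/2$. By Fact~\ref{fact:gauss} and~\eqref{eq:rho}, the probability is at most
\[
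|p-p'|/2+2\Pr[g_{v,b}\ge t>g_{w,\sigma b}]\le d+O\big(\min\{p,\sqrt{d\,p\,s}\}\big),
\]
where we used $\ln(2/p)\le4s$. Apply~\eqref{eq:trial}, and bound the minimum by $p$ when $s>K$. The expected fraction of violated constraints is then
\[
O\Big(\eps_\mu+W((K,\infty))+\cS\big[\sqrt{d\,p\,s}\ \Ind[1/4\le s\le K]\big]\Big).
\]
By Cauchy--Schwarz, the last term is at most $\sqrt{2\eps_\mu H_K}$.

\emph{Part 2.} Call $(e,b)$ \emph{good} if $s\le h$ and $d\le8\eps_\mu p$. Since $\cS[d]=2\eps_\mu$, Markov's inequality gives $\cS[p\,\Ind[\text{good}]]\ge1/2$. Put $\zeta=20\eps_\mu\le1/5$. A good pair has $p/2\le p'\le2p$. By~\eqref{eq:rho} it has $\rho\ge1-8\eps_\mu\ge0.92$, and hence $\rho^{-2}\le1+\zeta$.

Apply Fact~\ref{fact:gauss} with $x=\kappa p/2$, and note that $\kappa p\ge e^{-2h}/100$. Both $(v,b)$ and $(w,\sigma b)$ are selected with probability at least
\[
0.46\,(\kappa p/2)^{1+\zeta}\ge0.2\,\kappa p\,(e^{-2h}/100)^{\zeta}\ge0.07\,\kappa p\,e^{-2\zeta h}.
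\]
The probability that $b$ is selected at $v$ together with another label is at most $\kappa^2p$. The corresponding probability at $w$ is at most $\kappa^2p'\le2\kappa^2p$. Their sum is at most $0.03\,\kappa p\,e^{-h}$. Therefore
\[
\Pr[Z_v=b,\ Z_w=\sigma b]\ge0.04\,\kappa p\,e^{-2\zeta h}.
\]
Summing over the good pairs and applying~\eqref{eq:trial} finishes the proof.
\end{proof}

\section{Certifiable Small-Set Expanders}\label{sec:sse}

Throughout this section the constraint graph is a $(\lambda,\delta,D)$-certified small-set expander, and $\Lambda=2\ln(2/\delta)>1$.

\begin{algorithm}\label{alg:main}
Solve the SoS relaxation of degree $D+2T$. For each pseudodistribution obtained from the solution by conditioning on the labels of fewer than $T$ vertices, run
\begin{enumerate}
\item Algorithm~\ref{alg:thr};
\item Algorithm~\ref{alg:gauss} with $\kappa=e^{-h}/100$, for each integer $1\le h\le\lceil2\Lambda\rceil$;
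\item independent rounding, which draws the label of each vertex $v$ from $p_v$.
\end{enumerate}
Output the best assignment found.
\end{algorithm}

The analysis rests on three statements. The first is the usual reduction of global correlation~\cite{BRS}.

\begin{lemma}\label{lem:cond}
If $\val(I)\ge1-\eps$, then there is a distribution over the pseudodistributions $\mu$ considered by Algorithm~\ref{alg:main} under which $\E\eps_\mu\le\eps$ and $\E\Gamma\le1/T$. Each such $\mu$ has degree at least $D$.
\end{lemma}

\begin{proof}
Choose $u\sim\pi$ and $a\sim p_u$, and condition on $X_{u,a}=1$. In expectation, this preserves $\eps_\mu$ and increases $\E_v\sum_bp_v(b)^2$ by exactly $\Gamma$. The latter quantity lies in $[0,1]$. So it suffices to condition in this way $t$ times, for $t$ uniform in $\{0,\dots,T-1\}$.
\end{proof}

The second statement is the certificate, applied to the agreement set of $m+1$ samples.

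\begin{lemma}[Agreement inequality]\label{lem:agree}
For every degree-$D$ pseudodistribution, every integer $m\ge1$ and every $J\subseteq[0,\infty)$,
\[
\cS\big[y\,(y/M)^m\,\Ind[s,s'\in J]\big]\ \le\ (1-\lambda)W(J)+\frac\lambda\delta R_m(J),
\]
where $R_m(J)=\E_{u,v}\sum_a\sum_{b:\,s_v(b)\in J}p_u(a)\,q_{uv}(a,b)^{m+1}$.
\end{lemma}

The third is the entropy bound that follows from it.

\begin{theorem}[Entropy bound]\label{thm:entropy}
For a degree-$D$ pseudodistribution $\mu$, put $\xi=\eps_\mu/\lambda+\Gamma/\delta$. Then
\[
W((2\Lambda,\infty))\le600\,\xi\qquad\text{and}\qquad H_{2\Lambda}\le2400\,\Lambda\xi.
\]
\end{theorem}

We prove these two statements in Sections~\ref{sec:agree} and~\ref{sec:entropy}, after deducing the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For parts 1 and 2, take $T=\lceil10^6\Lambda/\delta^2\rceil$. By Lemma~\ref{lem:cond}, the algorithm considers some $\mu$ with $\eps_\mu\le2\eps$ and $\Gamma\le2/T$. Indeed, $\E[\eps_\mu/\eps+T\Gamma]\le2$ when $\eps>0$, and $\eps_\mu=0$ almost surely when $\eps=0$. Fix this $\mu$.

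\emph{Part 1.} Suppose first that $\Gamma/\delta\le\eps/\lambda$, so that $\xi\le3\eps/\lambda$. Combine Theorem~\ref{thm:entropy} with Theorem~\ref{thm:round}(1) for $K=2\Lambda$. The expected violation of Algorithm~\ref{alg:thr} is $O(\eps/\lambda+\eps\sqrt{\Lambda/\lambda})$, as required.

Otherwise $\xi\le3\Gamma/\delta\le6\cdot10^{-6}\delta/\Lambda$. Let $U$ be the set of vertices that Algorithm~\ref{alg:thr} does not fix. All labels at these vertices have surprisal at least $1/4$. So, for every value of the threshold,
\[
\pi(U)\le W([1/4,\infty))\le4H_{2\Lambda}+W((2\Lambda,\infty))\le10200\,\Lambda\xi\le\delta/2.
\]
Applying~\eqref{eq:cert} to the indicator of $U$ shows that its boundary has weight at least $\lambda\pi(U)/2$. Every constraint in the boundary is split, so~\eqref{eq:split} gives $\E_\tau\pi(U)\le16\eps_\mu/\lambda$. A violated constraint is split or has both ends in $U$. The expected violation is therefore $O(\eps/\lambda)$.

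\emph{Part 2.} Now $\xi\le2\eps/\lambda+2\cdot10^{-6}/\Lambda$ and $\eps\le10^{-5}\lambda$. Theorem~\ref{thm:entropy} gives $W((2\Lambda,\infty))\le1/8$ and $H_{2\Lambda}=O(1+\Lambda\eps/\lambda)$. For $h\ge1$ we have $W((h,2\Lambda])\le H_{2\Lambda}/h$. So the integer
\[
h=\min\big\{\lceil2\Lambda\rceil,\ \max\{1,\lceil8H_{2\Lambda}\rceil\}\big\}
\]
satisfies $W((h,\infty))\le1/4$. Theorem~\ref{thm:round}(2) gives expected value at least $e^{-80\eps h}/100=\Omega(\delta^{O(\eps^2/\lambda)})$.

\emph{Part 3.} Put $\tau=\delta\Delta/(4\lambda)\le1/4$ and take $T=\lceil1/\tau\rceil$. Let $\phi(x)=(1-x)^2/(1+x)$. On $[0,1]$ this function is convex and decreasing, and $\phi(x)\ge1-3x$. Consider any $\mu$ from Lemma~\ref{lem:cond}. Since $\cS[M]\le\cS[p+p'-y]=1+\eps_\mu$, Cauchy--Schwarz gives $\cS[y^2/M]\ge\phi(\eps_\mu)$.

We bound this sum from above in two pieces. For the terms with $M\le\tau$, use Lemma~\ref{lem:agree} with $m=1$ and $J=[\ln(1/\tau),\infty)$. We have
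\[
\sum_ap_u(a)q_{uv}(a,b)^2=p_v(b)^2+\sum_ap_u(a)\big(q_{uv}(a,b)-p_v(b)\big)^2,
\]
and so $R_1(J)\le\tau+\Gamma$. For the terms with $M>\tau$, use $y^2/M\le y\le pp'/\tau$. Altogether,
\[
\phi(\eps_\mu)\le1-\lambda+\frac\lambda\delta(\tau+\Gamma)+\frac{\cS[pp']}\tau.
\]
The expected value of independent rounding is at least $\cS[pp']$, provided that we use the following convention for loops. A loop $(v,v,\sigma)$ is satisfied with probability $\sum_by$, so on loops we keep $y$ in place of $pp'$; the bound $y^2/M\le y/\tau$ holds trivially there. Now average over $\mu$, using Jensen's inequality and $\E\Gamma\le\tau$. The expected value is at least $\tau(\Delta-2\lambda\tau/\delta)=\delta\Delta^2/(8\lambda)$.
\end{proof}

\subsection{Applying the certificate to agreement sets}\label{sec:agree}

\begin{proof}[Proof of Lemma~\ref{lem:agree}]
For $\tau>0$, let $S_v=\{b: s_v(b)\in J,\ p_v(b)\le\tau\}$. Take $m+1$ independent copies $X^{(0)},\dots,X^{(m)}$ of the pseudodistribution, and set
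\[
f_v=\sum_{b\in S_v}\prod_{i=0}^mX^{(i)}_{v,b}.
\]
By Fact~\ref{fact:prod}, this defines a degree-$D$ pseudoexpectation over $f\in\{0,1\}^V$, with
\[
\pE f_v=\sum_{b\in S_v}p_v(b)^{m+1},\qquad \pE f_uf_v=\sum_{a\in S_u,\,b\in S_v}p_{uv}(a,b)^{m+1}.
\]
For Boolean $f$, inequality~\eqref{eq:cert} reads $\pE\ip{f,Af}\le(1-\lambda)\pE\,\E f+\frac\lambda\delta\pE(\E f)^2$. On the left we keep only the pairs of labels that satisfy the constraint. This gives
\[
\cS\big[y^{m+1}\,\Ind[s,s'\in J,\ M\le\tau]\big]\le(1-\lambda)\E_v\sum_{b\in S_v}p_v(b)^{m+1}+\frac\lambda\delta\E_{u,v}\sum_{a\in S_u,\,b\in S_v}p_{uv}(a,b)^{m+1}.
\]
Integrate over $\tau\in(0,\infty)$ against $m\tau^{-m-1}\,\mathrm{d}\tau$, which turns $\Ind[x\le\tau]$ into $x^{-m}$. The left side and the first term on the right become those of the lemma. In the last term, a pair $(a,b)$ with both surprisals in $J$ contributes
\[
\frac{p_{uv}(a,b)^{m+1}}{\max\{p_u(a),p_v(b)\}^m}\le p_u(a)\,q_{uv}(a,b)^{m+1}.\qedhere
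\]
\end{proof}

\subsection{Bounding the entropy}\label{sec:entropy}

We first choose the number of samples according to the surprisal.

\begin{lemma}\label{lem:window}
Let $h\ge1/8$, $J\subseteq[h,\infty)$ and $m=\lceil\Lambda/h\rceil$. Then
\[
\frac\lambda2W(J)\le(m+1)\,\cS\big[d\,\Ind[s\in J]\big]+\cS\big[y\,\Ind[s\in J,\ s'\notin J]\big]+\frac{300\lambda\Gamma}\delta.
\]
\end{lemma}

\begin{proof}
We estimate both sides of Lemma~\ref{lem:agree}. Write $q=q_{uv}(a,b)$. The terms of $R_m(J)$ with $q\le e^{-h/2}$ are at most $e^{-hm/2}p_{uv}(a,b)$. Since $e^{-hm/2}\le\delta/2$, they add up to at most $\delta W(J)/2$.

In the other terms we have $p_v(b)\le e^{-h}\le e^{-h/2}q$. Hence
\[
q^{m+1}\le q^2\le(1-e^{-1/16})^{-2}\big(q-p_v(b)\big)^2\le300\big(q-p_v(b)\big)^2.
\]
It follows that $R_m(J)\le\delta W(J)/2+300\Gamma$, and the right side of Lemma~\ref{lem:agree} is at most $(1-\lambda/2)W(J)+300\lambda\Gamma/\delta$.

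On the left side, Bernoulli's inequality and~\eqref{eq:basic} give $y(y/M)^m\ge y-m(M-y)\ge y-md$. Using also $y\ge p-d$, we see that the left side is at least
\[
W(J)-(m+1)\,\cS\big[d\,\Ind[s\in J]\big]-\cS\big[y\,\Ind[s\in J,\ s'\notin J]\big].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
For the first bound, apply Lemma~\ref{lem:window} to $J=[h,\infty)$ with $h$ uniform in $[\Lambda,2\Lambda]$. Here $m=1$. The event $s\ge h>s'$ has probability at most $|s-s'|$, and $\cS[y|s-s'|]\le2\eps_\mu$ by~\eqref{eq:basic}. Therefore
\[
\frac\lambda2W((2\Lambda,\infty))\le4\eps_\mu+2\eps_\mu+300\lambda\Gamma/\delta.
\]

For the second bound, apply the lemma to $J_h=[h,2h]$ and integrate over $h\in[1/8,2\Lambda]$. Note that $s\in J_h$ exactly when $h\in[s/2,s]$. We treat the terms in turn.
\begin{itemize}
\item If $1/4\le s\le2\Lambda$, the interval $[s/2,s]$ lies in the range of integration. So $\int W(J_h)\,\mathrm{d}h\ge H_{2\Lambda}/2$.
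\item We have $m+1\le5\Lambda/h$, and $\int_{s/2}^s5\Lambda h^{-1}\,\mathrm{d}h=5\Lambda\ln2$. So the first term on the right contributes at most $10\Lambda\eps_\mu\ln2$.
\item The set $[s/2,s]\setminus[s'/2,s']$ has length at most $|s-s'|$. So the second term contributes at most $2\eps_\mu$.
\item The third term contributes at most $600\Lambda\lambda\Gamma/\delta$.
\end{itemize}
Thus $\frac\lambda4H_{2\Lambda}\le9\Lambda\eps_\mu+600\Lambda\lambda\Gamma/\delta$, which implies the claim.
\end{proof}

\section{UG on Noisy-Hypercube and Short-code graphs}\label{sec:cube}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
By Lemma~\ref{lem:hyp} with $\gamma=1/2$, the graph is a $(\lambda/2,1/(2C),O(D))$-certified small-set expander. Apply parts 1 and 3 of Theorem~\ref{thm:main}. If $\eps\le\lambda/12$, then $\Delta\ge\lambda/2-3\eps\ge\lambda/4$.
\end{proof}

The \emph{$\alpha$-noisy hypercube} of order $r$ is the walk on $\{0,1\}^r$ that flips each bit independently with probability $\alpha$. The vertices of a short code graph of order $r$ are the polynomials of degree at most $r$ over $\mathbb{F}_2$ in a given number (more than $2r$) of variables. One step adds a random product of $r$ linearly independent affine forms. The \emph{$\alpha$-noisy short code graph} takes $1+\alpha2^r$ such steps. We use the certificates of Barak et al.

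\begin{theorem}[\cite{BBHKSZ}, as stated in {\cite[Theorems 5.2 and 5.5]{BBKSS}}]\label{thm:certs}
There is a constant $\eta_0>0$ such that the following graphs of order $r$ are $(\lambda_t,9^t,4)$-certifiably hypercontractive:
\begin{enumerate}
\item the $\alpha$-noisy hypercube, for integers $1\le t\le r$, with $\lambda_t=1-(1-2\alpha)^t$;
\item the $\alpha$-noisy short code graph, for integers $1\le t\le\eta_02^r$, with $\lambda_t=1-(1-t2^{-r})^{1+\alpha2^r}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:cube}]
In both cases $\lambda_t\ge1-e^{-\alpha t}$. The values of $t$ used below are admissible once $r$ is large in terms of $\alpha$ and $c$.

For part 2, take $t=\lceil\alpha^{-1}\ln(8/c^2)\rceil$, and take $\gamma=c^2/8$ in Lemma~\ref{lem:hyp}. The graph is then certified with $\lambda\ge1-c^2/4$ and $\delta=4\gamma^39^{-t}=c^{O(1/\alpha)}$. For $\eps=1-c$ we have $\Delta\ge c^2/2-c^2/4$. Now apply Theorem~\ref{thm:main}(3).

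For part 1, take $t=\lceil1/\alpha\rceil$ and $\gamma=1/2$, which gives $\lambda\ge1/4$ and $\log(2/\delta)=O(1/\alpha)$. Theorem~\ref{thm:main}(1) gives the first bound. Theorem~\ref{thm:main}(2) gives the second when $\eps\le10^{-5}/4$. For larger $\eps$, the second bound follows from part 2 with $c=1/2$.
\end{proof}

\section{Johnson graphs}\label{sec:johnson}

In this section $X_A$ denotes the label of the $\ell$-set $A$, and $\mathsf{H}$ denotes Shannon entropy in nats. Let $r=(1+\alpha)\ell$ be the size of the union of the two ends of an edge. Put $N_\ell=0$, and for $j=\ell,\dots,1$ put
\[
M_{j-1}=\big\lceil2^r\eta^{-2}(N_j+1)^{\ell-j}\ln(2k)\big\rceil,\qquad N_{j-1}=N_j+rM_{j-1}.
\]
Then $N_{j-1}+1\le O(r2^r\eta^{-2}\ln(2k))\cdot(N_j+1)^\ell$, and so $N_0\le(\ln(2k)/\eta)^{\ell^{O(\ell)}}$. We may assume that $n\ge4rN_0/\eta$, since smaller instances can be solved by exhaustive search in the stated time.

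\begin{algorithm}\label{alg:j}\leavevmode
\begin{enumerate}
\item Solve the Sherali--Adams relaxation on sets of $(N_0+2r)^\ell$ variables. This gives consistent local distributions $\mu$ whose value is at least the optimum.
\item For $0\le j<\ell$, choose $t_j$ independently and uniformly from $\{0,r,\dots,(M_j-1)r\}$. Choose uniformly random disjoint sets $P_0,\dots,P_{\ell-1}\subseteq[n]$ with $|P_j|=t_j$. Put $R_j=P_j\cup\dots\cup P_{\ell-1}$ and $R_\ell=\emptyset$, so that $|R_j|\le N_j$.
\item For each $B\subseteq[n]\setminus R_0$ of size $j\le\ell$, let $Y_B$ be the tuple of variables $X_{B\cup Q}$ with $Q\subseteq R_j$ and $|Q|=\ell-j$. Write $Y_{\subsetneq B}=(Y_{B'})_{B'\subsetneq B}$.
\item In order of increasing $|B|$, and with fresh randomness for each $B$, sample $Y_B$ from $\mu$ conditioned on the sampled value of $Y_{\subsetneq B}$. If that value has probability zero, choose $Y_B$ arbitrarily.
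\item Give each $\ell$-set $A$ disjoint from $R_0$ the label $Y_A=X_A$. Label the other sets arbitrarily.
\end{enumerate}
\end{algorithm}

For an $r$-set $U$ disjoint from $R_0$, let $\mu_U$ be the law of $(Y_B)_{B\subseteq U,\,|B|\le\ell}$ under $\mu$. Let $\nu_U$ be its law under the sampling in step 4.

\begin{lemma}\label{lem:kl}
For random seeds $P_0,\dots,P_{\ell-1}$ and a uniform $r$-set $U$ disjoint from them, $\E\,\mathrm{KL}(\mu_U\|\nu_U)\le\eta^2$.
\end{lemma}

\begin{proof}
The law $\nu_U$ is the product of the conditional laws of $Y_B$ given $Y_{\subsetneq B}$. Order the sets $B\subseteq U$ by size. By the chain rule, and since conditioning does not increase entropy,
\begin{equation}\label{eq:kl}
\mathrm{KL}(\mu_U\|\nu_U)\le\sum_{B\subseteq U,\ 1\le|B|\le\ell}\Big(\mathsf{H}(Y_B\mid Y_{\subsetneq B})-\mathsf{H}\big(Y_B\mid Y_{B'}:B'\subseteq U,\ |B'|\le|B|,\ B'\ne B\big)\Big).
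\end{equation}
Fix $j\ge1$ and all the sizes $t_i$ other than $t_{j-1}$. Let $h(t)$ be the expectation of $\mathsf{H}(Y_B\mid Y_{\subsetneq B})$, over random seeds with $|P_{j-1}|=t$ and a random $j$-set $B$ disjoint from them. Adding elements to $P_{j-1}$ leaves $Y_B$ unchanged and enlarges $Y_{\subsetneq B}$. So $h$ is nonincreasing, and $0\le h\le(N_j+1)^{\ell-j}\ln k$.

Now let $B'\subseteq U$ satisfy $|B'|\le j$ and $B'\ne B$. Then $B''=B'\cap B$ is a proper subset of $B$. Every variable in $Y_{B'}$ has the form $X_{B''\cup Q}$ with
\[
Q\subseteq(U\setminus B)\cup R_{|B'|}\subseteq(U\setminus B)\cup R_{|B''|}.
\]
Since $|B''|\le j-1$, this variable becomes part of $Y_{B''}$ when we add $U\setminus B$ to $P_{j-1}$. The set $U\setminus B$ is a uniformly random set of $r-j$ new elements. So the term of~\eqref{eq:kl} for a random $j$-subset $B$ of $U$ has expectation at most
\[
h(t_{j-1})-h(t_{j-1}+r-j)\le h(t_{j-1})-h(t_{j-1}+r).
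\]
The average of this over $t_{j-1}$ telescopes, and is at most $(N_j+1)^{\ell-j}\ln k/M_{j-1}\le2^{-r}\eta^2$. There are at most $2^r$ terms in~\eqref{eq:kl}. Each entropy above involves only $\ell$-subsets of a set of at most $N_0+2r$ elements, so it is well defined under $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:johnson}]
To sample a uniform edge that avoids $R_0$, choose $U$ as in Lemma~\ref{lem:kl} and then a uniform edge whose ends have union $U$. Averaged over the seeds, this edge is uniform in the whole graph. So $\mu$ satisfies it with probability at least the optimum, $\mathrm{OPT}$. By Lemma~\ref{lem:kl} and Pinsker's inequality, the algorithm satisfies it with probability at least $\mathrm{OPT}-\eta/\sqrt2$. For any seeds, the fraction of edges that meet $R_0$ is at most $rN_0/n\le\eta/4$. The expected value is therefore at least $\mathrm{OPT}-\eta$.
\end{proof}

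\section{Hardness on expanders}\label{sec:hard}

We use the UGC in the following equivalent form~\cite{KKMO}, which is also the statement of~\cite[Theorem 1.1]{OAI}. For every $\eta_0\in(0,1/2)$ there is a finite abelian group $\Sigma$ such that it is NP-hard to distinguish loopless affine instances over $\Sigma$ of value at least $1-\eta_0$ from those of value at most $\eta_0$. A random assignment shows that $1/|\Sigma|\le\eta_0$.

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Let $I_0$ be such an instance, with stationary measure $\pi_0$, and let $\beta\in(0,1]$. Add a vertex $z$, and let $\pi$ give weight $\beta\pi_0$ to the old vertices and $1-\beta$ to $z$. Sample a constraint as follows.
\begin{itemize}
\item With probability $(1-\lambda)\beta$, use a constraint of $I_0$.
\item With probability $(1-\lambda)(1-\beta)$, use the identity loop at $z$.
\item With probability $\lambda$, draw $v,w\sim\pi$ independently. Use the identity if $v=w=z$, and a uniformly random translation otherwise.
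\end{itemize}
The stationary measure is $\pi$, and the last case ensures a spectral gap of at least $\lambda$. The random translations have total weight $\lambda(2\beta-\beta^2)$, and every assignment satisfies a $1/|\Sigma|$ fraction of them.

If $\val(I_0)\ge1-\eta_0$, some assignment violates weight at most $\beta\eta_0+\lambda(2\beta-\beta^2)$. If $\val(I_0)\le\eta_0$, every assignment violates weight at least $\beta(1-\eta_0)$. For part 1, take $\beta=\eps/(3\lambda)$ and $\eta_0=\lambda/3$. For part 2, take $\beta=1$, discard $z$, and choose $\eta_0\le\min\{\eta,\eps-\lambda\}$.
\end{proof}

\appendix

\section{Sum-of-squares Background}\label{app:sos}

A degree-$D$ pseudodistribution of maximum value can be computed in time $(nk)^{O(D)}$, and its value is at least $\val(I)$. A product of variables $X_{v,b}$ equals its own square modulo the axioms. Hence the moments on any $D/2$ vertices are those of a true distribution. If $\mu$ has degree $D+2$ and $p_u(a)>0$, then $P\mapsto\pE[X_{u,a}P]/p_u(a)$ is a pseudoexpectation of degree $D$. This is $\mu$ \emph{conditioned} on $X_{u,a}=1$. Averaging over $a\sim p_u$ recovers the original distribution on any two vertices.

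Pseudoexpectations over $\{0,1\}^V$ are defined in the same way, with the axioms $f_v^2=f_v$. Given a degree-$D$ pseudodistribution and copies $X^{(0)},\dots,X^{(m)}$ of its variables, define $\pE\prod_iP_i(X^{(i)})=\prod_i\pE P_i$ for polynomials $P_i$ of degree at most $D$, and extend linearly.

\begin{fact}\label{fact:prod}
Let $S_v\subseteq\Sigma$ and $f_v=\sum_{b\in S_v}\prod_iX^{(i)}_{v,b}$. Then $P\mapsto\pE P(f)$ is a degree-$D$ pseudoexpectation over $\{0,1\}^V$.
\end{fact}

\begin{proof}
A polynomial of degree $j$ in $f$ has degree at most $j$ in each copy. The moment matrix indexed by monomials of degree at most $D/2$ in each copy is a Kronecker power of the moment matrix of $\mu$. It is therefore positive semidefinite, and squares have nonnegative pseudoexpectation. If $\deg P\le D-2$, then in $\pE[f_v^2P(f)]$ we may replace $X^{(i)}_{v,a}X^{(i)}_{v,b}$ by $\Ind[a=b]X^{(i)}_{v,b}$, one copy at a time. The result is $\pE[f_vP(f)]$.
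\end{proof}

\section{Other certificates of small-set expansion}\label{app:cert}

Write $P\succeq Q$ if $P-Q$ is a sum of squares modulo the equations $f_v^2=f_v$. The first lemma is the usual deduction of expansion from hypercontractivity~\cite{BBHKSZ,BBKSS}, with the constants we need.

\begin{lemma}\label{lem:hyp}
Let $\lambda\in(0,1]$ and $\gamma\in(0,1/2]$, and let $D\ge4$ be even. A $(\lambda,C,D)$-certifiably hypercontractive graph is a $((1-\gamma)\lambda,\,4\gamma^3/C,\,D)$-certified small-set expander.
\end{lemma}

\begin{proof}
Constant functions show that $C\ge1$. The spectral decomposition of $L$ gives $\ip{f,Lf}\succeq\lambda(\E f-\ip{f,\Pi_\lambda f})$. The binary form $\gamma a^4+b^4/(8\gamma^3)-a^3b$ is nonnegative by Young's inequality, so it is a sum of squares. Since $f_v=f_v^3=f_v^4$, we get
\[
\ip{f,\Pi_\lambda f}\preceq\gamma\E f+\frac{\|\Pi_\lambda f\|_4^4}{8\gamma^3}\preceq\gamma\E f+\frac{C(\E f)^2}{8\gamma^3}.
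\]
Finally, $C/(8\gamma^3)\le(1-\gamma)C/(4\gamma^3)$.
\end{proof}

The second lemma starts from an arbitrary SoS proof of $\ip{f,Lf}\ge\lambda\E f$ from the axioms $f_v^2=f_v$ and $\E f\le\delta$. No bound on its coefficients is assumed.

\begin{lemma}\label{lem:any}
Let $\lambda,\delta\in(0,1]$. Suppose that, modulo the equations $f_v^2=f_v$,
\begin{equation}\label{eq:any}
\ip{f,Lf}-\lambda\E f=S_0+S_1\cdot(\delta-\E f),
\end{equation}
where $S_0,S_1$ are sums of squares of polynomials of degree at most $D/2$. Then the graph is a $(\lambda,\,\lambda\delta^2/(10D),\,O(D/\delta))$-certified small-set expander.
\end{lemma}

\begin{proof}
We damp $f$ so that its mean is at most $\delta/2$, and then make it Boolean again by independent sampling. All the relations $\succeq$ below have degree $O(D/\delta)$.

Put $x=\E f$, $N=\lceil2/\delta\rceil$ and $\omega=\delta^2/(2D)$. Let $z_v=f_v(1-x)^N$ if $\pi(v)\le\omega$, and $z_v=0$ otherwise. We have $0\preceq x\preceq1$, and hence $0\preceq z_v\preceq f_v\preceq1$. Expanding $1=(x+(1-x))^{N+1}$ shows that
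\[
\E z\preceq x(1-x)^N\preceq1/(N+1)\le\delta/2.
\]

For a polynomial $P$ in new variables $g=(g_v)$, let $\bB[P]$ be its formal expectation when the $g_v$ are independent Bernoulli variables with means $z_v$. That is, we multilinearize $P$ and substitute $z$. For multilinear $r$, the biased Fourier expansion gives
\[
\bB[r^2]=\sum_{S\subseteq V}c_S,\qquad c_S=(\partial_Sr(z))^2\prod_{v\in S}z_v(1-z_v)\succeq0.
\]
This remains true if the coefficients of $r$ are polynomials in $z$.

Let $\deg r\le D/2$ and fix $v$. Let $r_0,r_1$ be the restrictions of $r$ to $g_v=0$ and $g_v=1$. Then
\begin{align*}
\bB[(g_v-z_v)r^2]&=z_v(1-z_v)\,\bB[(r_1-r_0)(r_1+r_0)]\\
&\preceq\tfrac1\delta z_v(1-z_v)\,\bB[(r_1-r_0)^2]+\tfrac\delta4z_v(1-z_v)\,\bB[(r_1+r_0)^2]\\
&\preceq\tfrac1\delta\textstyle\sum_{S\ni v}c_S+\tfrac\delta4\,\bB[r^2].
\end{align*}
The last step uses the identity $\bB[r^2]-z_v(1-z_v)\bB[(r_1+r_0)^2]=\bB[(z_vr_1-(1-z_v)r_0)^2]$. The left side vanishes when $\pi(v)>\omega$. Multiply by $\pi(v)$ and sum over the other vertices. Since $c_S=0$ for $|S|>D/2$, we obtain
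\[
\bB[(\E g-\E z)r^2]\preceq\Big(\frac{\omega D}{2\delta}+\frac\delta4\Big)\bB[r^2]=\frac\delta2\bB[r^2].
\]
Together with $\E z\preceq\delta/2$, this gives $\bB[(\delta-\E g)r^2]\succeq0$.

Now apply $\bB$ to the identity~\eqref{eq:any}, written in the variables $g$. It follows that
\[
\ip{z,Az}\preceq\bB[\ip{g,Ag}]\preceq(1-\lambda)\E z\preceq(1-\lambda)x.
\]
It remains to compare $z$ with $f$. We have $f_vf_w-z_vz_w\preceq(f_v-z_v)+(f_w-z_w)$, and
\[
\E(f-z)\preceq x\big(1-(1-x)^N\big)+\frac1\omega\sum_v\pi(v)^2f_v\preceq(N+1/\omega)x^2.
\]
Hence $\ip{f,Af}\preceq(1-\lambda)x+2(N+1/\omega)x^2$. Since $2(N+1/\omega)\le10D/\delta^2$, this is~\eqref{eq:cert} with the stated parameters.
\end{proof}

\end{document}
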